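\documentclass[11pt,leqno]{amsart}
\usepackage{enumerate,amssymb,amsmath,amsthm}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\les}{\lesssim}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cL}{\mathcal L}
\DeclareMathOperator{\dv}{div}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}

\begin{document}

\begin{abstract}
Let $H=-\frac12\Delta+V$ act on $L^2(\R^n)$, $n\ge2$, where $V$ is a real symbol of order $-\mu<0$, and let $\chi(H)$ remove the spectrum near and below zero. For rapidly decaying potentials, $e^{-itH}\chi(H)$ is known to map $L^1$ to $L^\infty$ with norm $O(|t|^{-n/2})$. We show that this holds for all $\mu\ge1$, which includes Coulomb decay. For $0<\mu<1$ we prove large time decay at the rate $|t|^{-\frac12-\frac{(n-1)\mu}{1+\mu}}$ and construct potentials that attain it. Furthermore, if $n\ge3$ and $\mu<1$, the free rate fails for every potential that is a nonzero multiple of $|x|^{-\mu}$ near infinity.
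\end{abstract}

\title[Dispersive estimates for long-range potentials]{\textit{On dispersive estimates for Schr\"odinger operators with long-range potentials}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Our starting point is the program, pursued by Goldberg and Green \cite{GG} among many others, of deriving decay estimates for a Schr\"odinger evolution from $L^p$ bounds on its wave operators. That program does not reach potentials that decay like the Coulomb potential or more slowly. In this article we find the rate of dispersion for such potentials at energies away from zero. The free rate survives down to Coulomb decay and no further, and beyond that point we obtain the sharp exponent.

Let $H_0=-\frac12\Delta$ and $H=H_0+V$ on $\R^n$, $n\ge2$. The potential is real and smooth, and for some $\mu>0$ it satisfies
\begin{equation}\label{symbol}
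|\partial^\alpha V(x)|\le C_\alpha\la x\ra^{-\mu-|\alpha|}\qquad\text{for all }\alpha.
\end{equation}
The long-range case is $\mu\le1$. When $\mu>1$ the wave operators $W_\pm$ exist, and $e^{-itH}P_{ac}(H)=W_\pm e^{-itH_0}W_\pm^*$. If they are bounded on $L^\infty$, this identity gives
\begin{equation}\label{free}
\|e^{-itH}P_{ac}(H)\|_{L^1\to L^\infty}\les|t|^{-n/2}.
\end{equation}

Journ\'e, Soffer and Sogge \cite{JSS} proved \eqref{free} directly, and Yajima \cite{Yaj} proved the $L^p$ bounds for $W_\pm$. The hypotheses were later weakened in \cite{RS,BG,BS} and elsewhere. The effect of zero energy eigenvalues and resonances on $W_\pm$ was worked out in a series of papers that includes \cite{GG,Yaj4} and, for the endpoints, the recent work of Cheng, Miao and Yao \cite{CMY}. All of these concern potentials with more than inverse-square decay. A high energy cutoff allows somewhat less decay, as in \cite{Mou}, but still within the short-range class.

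Much less is known for long-range potentials. Strichartz estimates were obtained by Bouclet and Tzvetkov \cite{BT} and by Mizutani \cite{Miz}. They rest on the Isozaki--Kitada parametrix \cite{IK}, which controls incoming and outgoing waves separately and does not bound the full kernel. Pointwise decay has been proved for radial data with the repulsive Coulomb potential by Black, Toprak, Vergara and Zou \cite{BTVZ}, for the attractive Coulomb potential by Gao, Jia and Zhang \cite{GJZ}, and for negative Coulomb-like potentials on the line by Hoshiya and Taira \cite{HT1}. Hoshiya and Taira \cite{HT2} also showed that modified wave operators are unbounded on $L^p$ for $p\ne2$, so the intertwining argument is not available. We know of no earlier $L^1\to L^\infty$ estimate for a general class of long-range potentials in dimension $n\ge2$.

Fix $E_0>0$ and a smooth function $0\le\chi\le1$ with $\chi(E)=0$ for $E\le E_0$ and $\chi(E)=1$ for $E\ge2E_0$. For $0<\mu\le1$ put
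$$\gamma=\frac{(n-1)(1-\mu)}{2(1+\mu)}.$$
Our main result needs no sign, symmetry, smallness or spectral assumption.

\begin{theorem}\label{thm:main}
Let $n\ge2$ and let $V$ satisfy \eqref{symbol}.
\begin{enumerate}[i)]
\item If $\mu\ge1$, then $\|e^{-itH}\chi(H)\|_{L^1\to L^\infty}\les|t|^{-n/2}$.
\item If $0<\mu<1$, then
\begin{equation}\label{kernel}
|e^{-itH}\chi(H)(x,y)|\les|t|^{-n/2}\min\big(\la t\ra,\la x\ra,\la y\ra\big)^\gamma.
\end{equation}
In particular, for $|t|\ge1$,
$$\|e^{-itH}\chi(H)\|_{L^1\to L^\infty}\les|t|^{-\frac n2+\gamma}=|t|^{-\frac12-\frac{(n-1)\mu}{1+\mu}}.$$
\end{enumerate}
\end{theorem}

The exponent cannot be improved.

\begin{theorem}\label{thm:sharp}
For each $n\ge2$ and $0<\mu<1$ there are a potential satisfying \eqref{symbol} and times $t_j\to\infty$ with $\|e^{-it_jH}\chi(H)\|_{L^1\to L^\infty}\gtrsim t_j^{-\frac n2+\gamma}$.
\end{theorem}

Some loss occurs already for the simplest potentials. These also show that the cutoff $\chi$ is needed.

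\begin{theorem}\label{thm:power}
Let $V$ be smooth and equal to $\kappa|x|^{-\mu}$ for large $|x|$. Suppose that $\kappa>0$ and $n\ge2$, or that $\kappa<0$ and $n\ge3$. The following hold along sequences $t\to\infty$.
\begin{enumerate}[i)]
\item If $0<\mu<1$, then $\|e^{-itH}\chi(H)\|_{L^1\to L^\infty}\gtrsim t^{-\frac n2+\frac{1-\mu}{6(1+\mu)}}$.
\item If $0<\mu<2$, then $\|e^{-itH}\mathbf 1_{(0,\infty)}(H)\|_{L^1\to L^\infty}\gtrsim t^{-\frac n2+\frac{2-\mu}{6(2+\mu)}}$.
\end{enumerate}
Part ii) also holds for $V=\kappa/|x|$ on $\R^3$.
\end{theorem}

Thus for $n\ge3$ the free rate holds at positive energies for these potentials if and only if $\mu\ge1$. For the repulsive Coulomb potential, part ii) gives the lower bound $t^{-13/9}$, so the $t^{-3/2}$ estimate of \cite{BTVZ} does not extend to nonradial data. We do not determine the exact exponents for pure powers, and we prove no upper bound near zero energy.

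The following picture motivates the proof. The part of $V$ in $|x|\approx\ell$ deflects a ray of unit speed by an angle of about $\ell^{-\mu}$. It therefore acts as a lens of aperture $\ell$ and focal length at least $\ell^{1+\mu}$. A source at distance $R$ can be refocused only by lenses with $\ell\les L=R^{1/(1+\mu)}$, and the resulting gain in amplitude is at most $(L^2/R)^{(n-1)/2}=R^\gamma$. Accordingly, we delete the potential from the ball of radius $L$ and show that what remains produces no caustics. We then restore the deleted part one dyadic shell at a time, using oscillation only in the time at which a wave crosses the shell.

Several ingredients are classical. Position-dependent solutions of the Hamilton--Jacobi equation were used in long-range scattering by Yafaev \cite{Yaf1}; see also \cite{DG}. Our treatment of the shells is related to his representation of the scattering amplitude as a surface integral \cite{Yaf2}. The decomposition into packets at scale $R^{1/2}$ is standard, see for instance \cite{KT}. Goldberg and Visan \cite{GV} used focusing to disprove a dispersive estimate for rough potentials, and the proof of Theorem~\ref{thm:power} uses Gaussian packets as in \cite{Hag}.

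Section~\ref{sec:prelim} reduces Theorem~\ref{thm:main} to a single energy window and states the tools. Section~\ref{sec:main} estimates the kernel, apart from one lemma proved in Appendix~\ref{sec:app}. The lower bounds are in Section~\ref{sec:lower}.

\section{Preliminary Steps}\label{sec:prelim}

A symbol of order $-\mu<-1$ is also of order $-1$, so in Sections~\ref{sec:prelim} and \ref{sec:main} we take $0<\mu\le1$. By complex conjugation it suffices to treat $t>0$. Since $V$ is real, functions of $H$ have symmetric kernels. We write $O(R^{-\infty})$ for a quantity that is $O(R^{-N})$ for every $N$.

Choose $f_0\in C_c^\infty((\frac12,2))$ with $\sum_{j\in\mathbb Z}f_0(2^{-j}E)=1$ for $E>0$. For $\lambda^2\in2^{\mathbb Z}$ set $f_\lambda(E)=\chi(\lambda^2E)f_0(E)$. Then $f_\lambda=0$ for small $\lambda$ and $f_\lambda=f_0$ for large $\lambda$. By scaling,
\begin{equation}\label{dyadic}
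e^{-itH}\chi(H)(x,y)=\sum_{\lambda\gtrsim1}\lambda^nK^\lambda(\lambda^2t,\lambda x,\lambda y),
\end{equation}
where $K^\lambda(t,x,y)$ is the kernel of $e^{-itH^\lambda}f_\lambda(H^\lambda)$, with $H^\lambda=H_0+V^\lambda$ and $V^\lambda(x)=\lambda^{-2}V(x/\lambda)$. These potentials obey
$$|\partial^\alpha V^\lambda(x)|\les g\la x\ra^{-\mu-|\alpha|},\qquad g=\min(1,\lambda^{\mu-2}).$$
We drop $\lambda$ from the notation until the end of Section~\ref{sec:main}. All constants are uniform in $\lambda$.

\begin{prop}\label{prop:window}
For all $t>0$ and $x,y\in\R^n$,
\begin{equation}\label{window}
|K(t,x,y)|\les\la t\ra^{-n/2}\big(1+g^2\min(t,|x|,|y|)^{1-\mu}\big)^{\frac{n-1}{2(1+\mu)}}.
\end{equation}
Moreover, $|K(t,x,y)|\les\la t\ra^{-n}$ unless $t\approx|x-y|$ or $t\approx|x|+|y|$.
\end{prop}

Let $\phi$ be a smooth cutoff, equal to one for $|x|\le1$ and supported in $|x|\le2$. Let $\ell_0$ be a large power of two, to be fixed in Lemma~\ref{lem:speed}. Put $V_{\ell_0}=V$, and $V_\ell=(1-\phi(x/\ell))V$ for dyadic $\ell>\ell_0$. Then
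\begin{equation}\label{Vell}
|\partial^\alpha V_\ell(x)|\les g(\ell+|x|)^{-\mu-|\alpha|},
\end{equation}
with constants that do not depend on $\ell_0$ when $\ell>\ell_0$. Let $H_\ell=H_0+V_\ell$, and let $K_\ell$ be the kernel of $e^{-itH_\ell}f(H_\ell)$. Thus $K=K_{\ell_0}$.

Fix $\tilde f\in C_c^\infty((0,\infty))$ equal to one on $[\frac12,2]$. Lemmas~\ref{lem:calc}, \ref{lem:speed} and \ref{lem:core} hold equally with $\tilde f$ in place of $f$, except for part iii) of the first.

\begin{lemma}\label{lem:calc}
The following hold for every $N$, uniformly in $\ell$, $\ell'$ and $y$.
\begin{enumerate}[i)]
\item $|\partial_x^\alpha\partial_y^\beta f(H_\ell)(x,y)|\les\la x-y\ra^{-N}$. Hence $K_\ell$ and its derivatives are bounded.
\item If $V_\ell=V_{\ell'}$ on $B(y,r)$, then $\|(f(H_\ell)-f(H_{\ell'}))\delta_y\|_2\les\la r\ra^{-N}$.
\item If $\Theta\in C_c^\infty(\R^n)$ equals one near $\{1\le|\xi|\le2\}$, then $\|f(H_\ell)(1-\Theta(D))\delta_y\|_2\les\ell^{-N}$.
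\end{enumerate}
\end{lemma}

These facts are standard. Parts i) and iii) follow from the pseudodifferential functional calculus \cite[Theorem~8.7]{DS}, with $h=1$ and $h=1/\ell$ respectively. Part ii) follows from finite speed of propagation for $\cos(\tau\sqrt{H_\ell+C})$, as in \cite{CGT}.

Next we consider waves issued from a point, in coordinates centered at $z_0$:
\begin{equation}\label{udef}
u(s,z)=\big[e^{-isH_\ell}f(H_\ell)\partial^\alpha\delta_y\big](z_0+z),\qquad|z_0|\le200\ell,\quad|\alpha|\le1.
\end{equation}

\begin{lemma}\label{lem:speed}
There are constants $0<c_0<\frac14$ and $C_0>4$ such that for all $N$ and $\beta$, with some $M=M(N,\beta)$,
$$|\partial_z^\beta u(s,z)|\les\la y-z_0\ra^M(1+s+|z|)^{-N}\qquad\text{if }s\ge0,\ |z|\notin[c_0s,C_0s].$$
\end{lemma}

\begin{proof}
We quote the minimal and maximal velocity estimates \cite{Sk,HSS}. If $q$ satisfies \eqref{symbol} and $f\in C_c^\infty((0,\infty))$, there are $c,C>0$ such that for each $N$ and some $M$,
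\begin{equation}\label{velocity}
\sup_{s\ge0}\big\|(1+s+|z|)^N\mathbf 1_{\{|z|\notin[cs,Cs]\}}e^{-is(H_0+q)}f(H_0+q)\la z\ra^{-M}\big\|_{L^2\to L^2}<\infty.
\end{equation}
These are commutator estimates. Their constants depend on $q$ only through finitely many $C_\alpha$ and the Mourre estimate on the support of $f$. The Mourre estimate holds near every positive energy, as there are no positive eigenvalues \cite{Mourre,FH}.

Take $q(z)=V_\ell(z_0+z)$. By \eqref{Vell} and $|z_0|\le200\ell$, these potentials satisfy \eqref{symbol} uniformly. If $A$ is the generator of dilations, then
$$i[H_0+q,A]=2(H_0+q)-2q-z\cdot\nabla q,\qquad|2q+z\cdot\nabla q|\les g\ell^{-\mu}.$$
So for $\ell_0$ large the Mourre estimate is uniform over all $\ell>\ell_0$. It is also uniform for $\ell=\ell_0$ and $\lambda$ large. There remain finitely many $\lambda$, with $z_0$ bounded, and for these we translate the estimate for $z_0=0$. Finally, insert on both sides of the propagator a cutoff function of $H_\ell$ that equals one on the support of $f$. Lemma~\ref{lem:calc}\,i) then turns \eqref{velocity} into the stated pointwise bound.
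\end{proof}

Our last tool removes the long-range phase. Fix $\zeta\in C_c^\infty((0,\infty))$ with $\zeta=1$ on $[c_0,C_0]$. Given a smooth real potential $q$, set
\begin{equation}\label{Wdef}
W(s,z)=q(z)\zeta(|z|/s),\qquad s\ge T\ge1.
\end{equation}
Suppose that, for some $g>0$,
\begin{equation}\label{Whyp}
|\partial_z^\alpha W|\les g(L+|z-z_*|)^{-\mu-|\alpha|},\qquad T^{1/2}\le L\le T,\quad|z_*|\le4T.
\end{equation}
Let $Z(s,\eta)$ solve $\ddot Z=-\nabla W(s,Z)$ with $Z(T)=T\eta$ and $\dot Z(T)=\eta$.

\begin{lemma}\label{lem:HJ}
Assume that $\eps:=gTL^{-1-\mu}$ is sufficiently small.
\begin{enumerate}[i)]
\item We have $|Z(s,\eta)/s-\eta|\les\eps$. The problem
$$\partial_sS+\tfrac12|\nabla S|^2+W=0,\qquad S(T,z)=|z|^2/2T,$$
has a smooth solution for all $s\ge T$, and $B(s,Y)=(\nabla S)(s,sY)-Y$ satisfies
\begin{equation}\label{Bbound}
|\partial_Y^\alpha B|\les\eps\,T^{(|\alpha|-1)_+/2}(T/s)^{\mu/2}.
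\end{equation}
\item If $u(s,z)=s^{-n/2}e^{iS(s,z)}w(s,z/s)$, then
\begin{gather}
(i\partial_s-H_0-W)u=is^{-n/2}e^{iS}(\cL w)(s,z/s),\notag\\
\cL=\partial_s+\frac1s\Big(B\cdot\nabla+\frac12\dv B\Big)-\frac i{2s^2}\Delta.\label{Ldef}
\end{gather}
\item Fix $\eta$, put $X=T^{1/2}(Y-Z(s,\eta)/s)$, and let
$$\|w(s)\|_k=\sum_{|\alpha|+|\beta|\le k}\|X^\alpha\partial_X^\beta w(s)\|_{L^2(dX)}.$$
For Schwartz-valued $w$ and every $k$, uniformly in $s$, $\eta$ and the parameters,
\begin{equation}\label{energy}
\|w(s)\|_k\les\|w(T)\|_k+\int_T^s\|\cL w(\sigma)\|_k\,d\sigma.
\end{equation}
\end{enumerate}
\end{lemma}

The proof is in Appendix~\ref{sec:app}.

\section{Main Estimates for $K(t,x,y)$}\label{sec:main}

For dyadic $L\ge\ell_0$ we write
\begin{equation}\label{telescope}
K=K_L+\sum_{\ell_0\le\ell<L}(K_\ell-K_{2\ell}).
\end{equation}
We first describe waves issued from the ball of radius $O(\ell)$. We then estimate $K_L$ for a distant source, and finally the differences.

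\subsection{Estimates when $|y|\les\ell$}

\begin{lemma}\label{lem:core}
Let $u$ be given by \eqref{udef}. There are constants $T$ and $M_0$ such that the following hold for $s\ge T$.
\begin{enumerate}[i)]
\item $\|u(s)\|_\infty\les\la y-z_0\ra^{M_0}s^{-n/2}$.
\item If $y=z_0$, then in the region $c_0s\le|z|\le C_0s$ we have $u=e^{iS}a$, where $S$ is real and
$$|a|+s|\partial_sa|\les s^{-n/2},\qquad\partial_s^2S\gtrsim1/s.$$
\item If $t\ge s$, then $t^{n/2}\|u(t)\|_\infty\les s^{n/2}\|u(s)\|_\infty+\la y-z_0\ra^{M_0}/s$.
\end{enumerate}
\end{lemma}

\begin{proof}
Define $W$ by \eqref{Wdef} with $q(z)=V_\ell(z_0+z)$. On its support $|z|\approx s\ge T$. Hence \eqref{Whyp} holds with $g=1$, $L=T$ and $z_*=0$, so that $\eps=T^{-\mu}$. Fix $T$ large, and write $u=s^{-n/2}e^{iS}w(s,z/s)$. Since $u$ solves the equation with potential $q$,
$$(\cL w)(s,z/s)=-is^{n/2}e^{-iS}(q-W)u.$$
The right side vanishes for $c_0s\le|z|\le C_0s$, and the derivatives of $S$ grow at most polynomially. Take $\eta=0$ and $k=n+2$ in Lemma~\ref{lem:HJ}\,iii). Lemmas~\ref{lem:calc} and \ref{lem:speed} give, for some $M_0$,
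$$\|w(T)\|_k+s^2\|\cL w(s)\|_k\les\la y-z_0\ra^{M_0}.$$
By \eqref{energy} and Sobolev embedding, $w$ and its first two $Y$ derivatives are $O(\la y-z_0\ra^{M_0})$. This proves i).

If $y=z_0$, then \eqref{Ldef} shows that $\partial_sw=O(1/s)$. This gives the bounds on $a=s^{-n/2}w(s,z/s)$. Differentiating the Hamilton--Jacobi equation yields
$$\partial_s^2S=\nabla S\cdot(\nabla^2S)\nabla S+\nabla S\cdot\nabla W-\partial_sW.$$
By \eqref{Bbound} and $|\nabla W|+|\partial_sW|\les s^{-1-\mu}$, this equals $s^{-1}(|z/s|^2+O(\eps))$ in the stated region. This proves ii).

Along the curves $\dot Y=B/s$ we have
$$\frac{dw}{ds}=-\frac{\dv B}{2s}\,w+O\big(\la y-z_0\ra^{M_0}s^{-2}\big).$$
Since $s^{-1}\|\dv B\|_\infty$ is integrable, iii) follows.
\end{proof}

\subsection{Estimates when the source is within the focal length}

\begin{lemma}\label{lem:lens}
There is $\eps_1>0$ with the following property. Fix $c,M>0$. Let $R=|y|$ be large, and suppose that
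$$R^{1/2}\le L\le R,\qquad gR\le\eps_1L^{1+\mu},\qquad cR\le t\le R^M.$$
Then $|K_L(t,x,y)|\les t^{-n/2}$ for all $x$. Moreover, $K_L(t,x,y)=O(R^{-\infty})$ unless $t/4\le|x-y|\le4t$.
\end{lemma}

\begin{proof}
Take $\Theta$ as in Lemma~\ref{lem:calc}\,iii), supported in $\frac34\le|\xi|\le\frac52$. Then
\begin{equation}\label{KL}
K_L(t,\cdot,y)=f(H_L)e^{-itH_L}\Theta(D)\delta_y+O(R^{-\infty})
\end{equation}
in $L^\infty$. A smooth partition of unity at scale $R^{-1/2}$ in frequency gives
$$\Theta(D)\delta_y=\sum_\eta\psi_\eta,\qquad\psi_\eta(x)=R^{-n/2}e^{i\eta\cdot(x-y)}G_\eta\big(R^{-1/2}(x-y)\big).$$
Here $\eta\in R^{-1/2}\mathbb Z^n$, $\frac12\le|\eta|\le3$, and the $G_\eta$ are bounded in the Schwartz class.

Let $x_\eta(t)$ solve $\ddot x=-\nabla V_L(x)$ with $x(0)=y$ and $\dot x(0)=\eta$, and consider any $\frac14\le|\eta|\le4$. As long as $|\dot x_\eta-\eta|\le\frac18$, the component of $x_\eta$ along $\eta$ increases at a rate at least $\frac18$. Hence
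$$\int(L+|x_\eta|)^{-m}\,dt\les L^{1-m}\qquad(m>1).$$
It follows that $|\dot x_\eta-\eta|\les gL^{-\mu}\le\eps_1$ for all $t$. Splitting the next integral at $\sigma=16R$, we also get
$$\int_0^\infty\sigma|\nabla^2V_L(x_\eta(\sigma))|\,d\sigma\les gRL^{-1-\mu}+gR^{-\mu}\les\eps_1.$$
Put $Y_\eta(t)=(x_\eta(t)-y)/t$, so that
$$Y_\eta(t)=\eta-\int_0^t(1-\sigma/t)\nabla V_L(y+\sigma Y_\eta(\sigma))\,d\sigma.$$
Differentiating in $\eta$ shows that $\eta\mapsto Y_\eta(t)$ differs from the identity by $O(\eps_1)$ in $C^1$. For $\eps_1$ small we conclude that
\begin{equation}\label{separate}
|Y_\eta(t)-Y_{\eta'}(t)|\ge\tfrac12|\eta-\eta'|\qquad\text{if }\tfrac12\le|\eta|,|\eta'|\le3.
\end{equation}

Now fix a lattice point $\eta$, and change coordinates to
$$s=t+R,\qquad z=x-y+R\eta.$$
Define $W$ by \eqref{Wdef} with $T=R$ and $q(z)=V_L(z+y-R\eta)$. Then \eqref{Whyp} holds with $z_*=R\eta-y$ and $\eps\le\eps_1$. Indeed, a derivative falling on $\zeta$ contributes $s^{-1}$, and $L+|z-z_*|\les s$ on the support of $W$. The curve $Z(s,\eta)$ stays where $\zeta=1$, so it is $x_\eta(t)$ in the new coordinates.

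Let $v_\eta$ solve $(i\partial_s-H_0-W)v_\eta=0$ with $v_\eta=\psi_\eta$ at $s=R$, and write $v_\eta=s^{-n/2}e^{iS}w$. At $s=R$ we have $x-y=R^{1/2}X$. Thus $w(R)$ is a unimodular constant times $e^{-i|X|^2/2}G_\eta(X)$, and it is bounded in every norm $\|\cdot\|_k$. By \eqref{energy}, for all $N$ and $t\ge0$,
\begin{equation}\label{packet}
|v_\eta|\les(t+R)^{-n/2}\Big\la\frac{R^{1/2}(x-x_\eta(t))}{t+R}\Big\ra^{-N}.
\end{equation}
On the support of $q-W$ we have $|X|\gtrsim R^{1/2}$, so $\|(q-W)v_\eta\|_2=O(R^{-\infty})$. Duhamel's formula and $t\le R^M$ give
$$\Big\|e^{-itH_L}\Theta(D)\delta_y-\sum_\eta v_\eta\Big\|_2=O(R^{-\infty}).$$

For $t\ge cR$, the bound \eqref{packet} reads
$$|v_\eta|\les t^{-n/2}\big\la R^{1/2}\big((x-y)/t-Y_\eta(t)\big)\big\ra^{-N}.$$
By \eqref{separate}, $\sum_\eta|v_\eta|\les t^{-n/2}$. The sum is $O(R^{-\infty})$ unless $\frac13\le|x-y|/t\le\frac72$. Both assertions now follow from \eqref{KL} and the kernel bound for $f(H_L)$.
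\end{proof}

\subsection{Estimates for a single shell}

\begin{lemma}\label{lem:shell}
Fix $M$. Let $R=|y|\le|x|$ be large, $\ell_0\le\ell\le R/100$, and $0<t\le R^M$. Then $(K_\ell-K_{2\ell})(t,x,y)=O(R^{-\infty})$ unless $t\approx|x|$, in which case
$$|(K_\ell-K_{2\ell})(t,x,y)|\les\ell^{n-1}R^{-\frac{n-1}2}t^{-\frac n2}.$$
The constants in $t\approx|x|$ depend only on $c_0$ and $C_0$.
\end{lemma}

\begin{proof}
Let $\psi=\phi(\cdot/4\ell)$, so that $(1-\psi)(V_\ell-V_{2\ell})=0$. Differentiating $e^{-i(t-s)H_\ell}(1-\psi)e^{-isH_{2\ell}}$ in $s$ gives
$$(1-\psi)e^{-itH_{2\ell}}-e^{-itH_\ell}(1-\psi)=\frac i2\int_0^te^{-i(t-s)H_\ell}[\Delta,\psi]e^{-isH_{2\ell}}\,ds.$$
Multiply by $f(H_\ell)$ on the left and by $\tilde f(H_{2\ell})$ on the right, and evaluate the kernels at $(x,y)$. By Lemma~\ref{lem:calc}, up to errors that are $O(R^{-\infty})$ in $L^2$,
$$(1-\psi)f(H_\ell)\delta_x=f(H_{2\ell})\delta_x,\qquad(1-\psi)\tilde f(H_{2\ell})\delta_y=\tilde f(H_\ell)\delta_y.$$
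So the left side becomes $(K_{2\ell}-K_\ell)(t,x,y)+O(R^{-\infty})$.

The operator $[\Delta,\psi]$ has order one. Its coefficients are $O(1/\ell)$ and are supported in $|z_0|\le8\ell$. By the symmetry of the kernels, the right side is therefore bounded by a constant times
\begin{equation}\label{shellint}
\ell^{n-1}\sup_{|z_0|\le8\ell}\ \sum_{|\alpha|\le1}\Big|\int_0^tu_1(t-s)u_2(s)\,ds\Big|,
\end{equation}
where
$$u_1(\tau)=[e^{-i\tau H_\ell}f(H_\ell)\delta_{z_0}](x),\qquad u_2(s)=[e^{-isH_{2\ell}}\tilde f(H_{2\ell})\partial^\alpha\delta_{z_0}](y).$$
Both are of the form \eqref{udef}, with the source at $z_0$.

Let $I$ be the interval of those $s$ for which $|x-z_0|/(t-s)$ and $|y-z_0|/s$ both lie in $[c_0,C_0]$. Outside $I$ one factor is $O(R^{-\infty})$ by Lemma~\ref{lem:speed}, and the other is bounded. On $I$ we have $s\approx R$ and $t-s\approx|x|$. So $I$ is empty unless $t\approx|x|$, and $|I|\les R$.

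By Lemma~\ref{lem:core}\,ii), the integrand on $I$ is $e^{i\Phi(s)}a(s)$ with
$$\Phi''\gtrsim\frac1{t-s}+\frac1s\gtrsim\frac1R,\qquad\sup_I|a|+\int_I|a'|\,ds\les t^{-n/2}R^{-n/2}.$$
Van der Corput's lemma bounds the integral by $R^{1/2}t^{-n/2}R^{-n/2}$. Inserting this in \eqref{shellint} completes the proof.
\end{proof}

\subsection{The Proof of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Proposition~\ref{prop:window}]
Since $K$ is bounded and symmetric, we may assume that $t$ is large and $R=|y|\le|x|$. Call a term negligible if it is $O(t^{-n})$. We use a large constant $M$, a small constant $c$, and a large constant $R_0$ chosen after them.

\emph{Case 1: $R\le R_0$.} Apply Lemmas~\ref{lem:core}\,i) and \ref{lem:speed} with $\ell=\ell_0$ and $z_0=0$. They show that $|K|\les t^{-n/2}$, and that $K$ is negligible unless $t\approx|x|$. In the remaining cases $R>R_0$.

\emph{Case 2: $t\le cR$.} Use \eqref{telescope} with $R/200<L\le R/100$. For small $c$ the relation $t\approx|x|$ of Lemma~\ref{lem:shell} fails, so the sum is $O(R^{-\infty})$. Apply Lemmas~\ref{lem:core}\,i) and \ref{lem:speed} with $\ell=L$ and $z_0=y$. They show that $|K_L|\les t^{-n/2}$, and that $K_L$ is negligible unless $t\approx|x-y|$.

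\emph{Case 3: $cR\le t\le R^M$.} Let $L$ be the least dyadic number with
$$L\ge\max\big(R^{1/2},(gR/\eps_1)^{1/(1+\mu)}\big).$$
Then $\ell_0<L\le R/100$ if $R_0$ is large. Since $n\ge2$, the bounds of Lemma~\ref{lem:shell} form a geometric series. Together with Lemma~\ref{lem:lens} they give
$$|K|\les t^{-n/2}(L^2/R)^{\frac{n-1}2}\les t^{-n/2}(1+g^2R^{1-\mu})^{\frac{n-1}{2(1+\mu)}}.$$
This is \eqref{window}, because $R\les t$. The same lemmas show that $K$ is negligible unless $t\approx|x-y|$ or $t\approx|x|$.

\emph{Case 4: $t\ge R^M$.} Take $\ell=\ell_0$ and $z_0=0$. For $M$ large, Lemma~\ref{lem:speed} shows that $K(t,x',y)$ is negligible for every $x'$ with $|x'|\notin[c_0t,C_0t]$. At time $s=R^M$ this covers all $|x'|\le R$, while Case 3 covers all $|x'|\ge R$. Hence
$$s^{n/2}\|K(s,\cdot,y)\|_\infty\les(1+g^2R^{1-\mu})^{\frac{n-1}{2(1+\mu)}}.$$
If $M\ge M_0$, Lemma~\ref{lem:core}\,iii) extends this bound to all $t\ge s$.

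Since $|x|\approx|x|+|y|$, this proves both assertions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Apply Proposition~\ref{prop:window} to each term of \eqref{dyadic}. For fixed $t,x,y$, only boundedly many $\lambda$ satisfy $\lambda^2t\approx\lambda|x-y|$ or $\lambda^2t\approx\lambda(|x|+|y|)$. For these we use \eqref{window} and
$$g^2\min(\lambda^2t,\lambda|x|,\lambda|y|)^{1-\mu}\les\lambda^{-2}\min(t,|x|,|y|)^{1-\mu}.$$
Each such term is therefore bounded by the right side of \eqref{kernel}. The other terms contribute at most $\sum_\lambda\lambda^n\la\lambda^2t\ra^{-n}\les t^{-n/2}$. This proves \eqref{kernel} for $0<\mu\le1$, and the case $\mu=1$ is part i).
\end{proof}

\section{Focusing and Lower Bounds}\label{sec:lower}

Write $x=(x_1,x')$, and let $e_1,\dots,e_n$ be the standard basis.

\subsection{A perfect lens}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
After a dilation we may assume that $\chi=1$ near $\frac12$. Fix an integer $k$ with $\mu(k+1)\ge2$. Fix an even $\varphi\in C_c^\infty(\R)$, supported in $1\le|X_1|\le2$, with $\int_{-\infty}^0\varphi=1$.

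We first design the profile of the lens. For $0\le j\le k$ define $\Gamma_j(\sigma,X)$ on $[-3,0]\times\R^n$ by
$$\partial_\sigma\Gamma_j=-\varphi(X_1+\sigma)h_j(X')-\frac12\sum_{l+m=j-1}\nabla\Gamma_l\cdot\nabla\Gamma_m,\qquad\Gamma_j(-3,X)=\frac{3^j}2|X|^2.$$
Then $\Gamma_j(0,0,X')=G_j(X')-h_j(X')$, where $G_j$ depends only on $h_0,\dots,h_{j-1}$. Choose successively $h_j\in C_c^\infty(\{|X'|<2\})$ equal to $G_j$ on $|X'|\le1$. Put $h_\theta=\sum\theta^jh_j$ and $\Gamma=\sum\theta^j\Gamma_j$. For $|X|\le1$ and small $\theta$,
\begin{gather}
\partial_\sigma\Gamma+\tfrac\theta2|\nabla\Gamma|^2+\varphi(X_1+\sigma)h_\theta(X')=O(\theta^{k+1}),\label{eik}\\
\Gamma(-3,X)=\frac{|X|^2}{2(1-3\theta)}+O(\theta^{k+1}),\label{eikinit}\\
\Gamma(0,X_1,X')+\Gamma(0,-X_1,X')=X_1^2\big(1+O(\theta)\big).\label{flat}
\end{gather}
For \eqref{flat}, note that the left side is even in $X_1$ and vanishes at $X_1=0$, and that $\Gamma_0(0,X)=X_1^2/2$. The error term there is $O(\theta)$ in $C^\infty$.

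For $b=2,4,8,\dots$ put $\theta=b^{-\mu}$ and $c_b=10be_2$, and define
$$V(x)=\sum_b\theta\,\varphi(x_1/b)\,h_\theta\big((x-c_b)'/b\big).$$
The term indexed by $b$ is supported where $|x_1|\le2b$ and $8b\le|x'|\le12b$. So the supports are disjoint, $V$ satisfies \eqref{symbol}, and $V$ is even in $x_1$.

Fix a large $b$ and put
$$R=b/\theta=b^{1+\mu},\qquad F=b\theta=b^{1-\mu},\qquad y=c_b-Re_1.$$
Let $\rho\ge0$ be smooth and supported in $|X|\le\frac12$, with $\rho(0)>0$. Using the unitary Fourier transform, define $\psi$ by $\hat\psi(\xi)=e^{-iy\cdot\xi}\rho((\xi-e_1)/\theta)$. Then $\|\psi\|_1\approx1$ and $\|\psi\|_2^2\approx\theta^n$. Call an error admissible if its $L^2$ norm is $O(F^{-1}\|\psi\|_2)$.

The potential vanishes on $B(y,R/2)$, so $\|(H-\frac12)^m\psi\|_2\les\theta^m\|\psi\|_2$ for each $m$. Hence $\psi-\chi(H)\psi$ is admissible.

For $0\le s\le R-3b$ the ball $B(y+se_1,b)$ misses the support of $V$. Outside this ball, integration by parts gives
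$$|e^{-isH_0}\psi(x)|\les\theta^n(\theta|x-y-se_1|)^{-N}.$$
Since $F$ is a positive power of $b$, Duhamel's formula shows that $e^{-isH}\psi-e^{-isH_0}\psi$ is admissible for these $s$.

Introduce $\sigma$ and $X$ by $s=R+b\sigma$ and $x=y+se_1+bX$. Recall that
$$e^{-isH_0}\psi(y+z)=(is)^{-n/2}e^{i|z|^2/2s}\big[e^{-i\Delta/2s}\rho((\cdot-e_1)/\theta)\big](z/s).$$
At $\sigma=-3$ we have $s\theta^2\approx F$, so dropping $e^{-i\Delta/2s}$ causes an admissible error. By \eqref{eikinit} and $F\theta^{k+1}\le F^{-1}$, the solution at that time agrees up to an admissible error with
\begin{equation}\label{ansatz}
(iR)^{-n/2}e^{i(s/2+bX_1)}e^{iF\Gamma(\sigma,X)}A(\sigma,X),
\end{equation}
where $A(-3,X)=(1-3\theta)^{-n/2}\rho(X/(1-3\theta))$. Extend $A$ to $-3\le\sigma\le0$ by solving
$$\partial_\sigma A+\theta\big(\nabla\Gamma\cdot\nabla A+\tfrac12A\Delta\Gamma\big)=0.$$
Then $A=\rho+O(\theta)$ in $C^\infty$, and $A$ is supported in $|X|<1$. There the Schr\"odinger equation for $U=e^{iF\Gamma}A$ reads
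$$i\partial_\sigma U=-\tfrac1{2b}\Delta U+F\varphi(X_1+\sigma)h_\theta(X')U.$$
By \eqref{eik} it holds with an error $O(F\theta^{k+1}+b^{-1})=O(F^{-1})$. So $u=e^{-iRH}\psi$ equals \eqref{ansatz} at $\sigma=0$, up to an admissible error.

Let $\tilde\psi(x)=\psi(-x_1,x')$. Since the propagator is symmetric and $V$ is even in $x_1$,
$$\int\tilde\psi\,e^{-2iRH}\chi(H)\psi\,dx=\int u(-x_1,x')u(x_1,x')\,dx+O(F^{-1}\theta^n).$$
Insert \eqref{ansatz}. The factors $e^{\pm ibX_1}$ cancel and $R^{-n}b^n=\theta^n$. By \eqref{flat} and stationary phase in $X_1$, the absolute value of this pairing is
$$\sqrt\pi\,\theta^nF^{-1/2}\Big(\int\rho(0,X')^2\,dX'+o(1)\Big).$$
Finally, $\theta^nF^{-1/2}=R^{-\frac n2+\gamma}$ and $\|\psi\|_1=\|\tilde\psi\|_1\approx1$. This proves the theorem, with the times $2b^{1+\mu}$.
\end{proof}

\subsection{Pure powers}

\begin{proof}[Proof of Theorem~\ref{thm:power}]
We first find a pair of conjugate points. Let $q(Z)=\kappa|Z|^{-\mu}$. For small $\theta>0$ let $Z(\sigma)$ solve $\ddot Z=-\theta\nabla q(Z)$ with $Z(0)=e_2$ and $\dot Z(0)=e_1$. Then $\dot Z=e_1+O(\theta)$ and $|Z|\approx\la\sigma\ra$. In the time $\tau=\theta\sigma$, the linearized equation is
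\begin{equation}\label{Jacobi}
J''=-Q_\theta(\tau)J,\qquad Q_\theta(\tau)=\theta^{-1}\nabla^2q(Z(\tau/\theta)).
\end{equation}
We have $\int|Q_\theta|\,d\tau\les1$. As $\theta\to0$, dominated convergence gives $Q_\theta\to Q\delta_0$ weakly, where $Q=\int\nabla^2q(e_2+\sigma e_1)\,d\sigma$.

For some $a_0>0$ we have $\int\nabla'q(\sigma,Z')\,d\sigma=-a_0\kappa|Z'|^{-\mu-1}Z'$. Hence $Q_{22}=a_0\kappa\mu$, and $Q_{33}=-a_0\kappa$ if $n\ge3$. Under our hypotheses one of these entries is a positive number $m$.

Consider the form $\int_{-a}^a(|J'|^2-Q_\theta J\cdot J)\,d\tau$ on $H^1_0(-a,a)$. It is positive for small $a$, uniformly in $\theta$. For $a=4/m$ and small $\theta$ it is negative on $1-|\tau|/a$ times the corresponding basis vector. So there are $\tau_*\approx1$ and a solution $J_*$ of \eqref{Jacobi} with $J_*(\pm\tau_*)=0$, normalized so that $e=J_*'(-\tau_*)$ is a unit vector. By Gronwall's inequality, the flow of \eqref{Jacobi} and its inverse are uniformly bounded on $[-\tau_*,\tau_*]$.

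Now choose a large length $b$ and a speed $v$ with $\theta=b^{-\mu}v^{-2}$. Put $F=b^{1-\mu}/v$, which will be comparable to a positive power of $b$. Change variables by
$$\text{time}=\frac{b\tau}{v\theta},\qquad x=b\big(Z(\tau/\theta)+F^{-1/2}X\big),$$
and remove the usual Galilean phase along the trajectory. The interval $[-\tau_*,\tau_*]$ corresponds to a time $t=2\tau_*b/(v\theta)$, and the unit of length in $X$ is $bF^{-1/2}\approx t^{1/2}$. The Schr\"odinger equation becomes
$$i\partial_\tau w=-\tfrac12\Delta w+\tfrac12(Q_\theta X\cdot X)w+r(\tau,X)w.$$
For $|X|\le cF^{1/2}$ with $c$ small, Taylor's formula gives
\begin{equation}\label{cubic}
|r(\tau,X)|\les F^{-1/2}\theta^{-1}\la\tau/\theta\ra^{-3-\mu}|X|^3.
\end{equation}

Let $\Lambda=\delta F^{1/6}$ with $\delta$ small. Let $w$ solve the equation with $r=0$. For $w(-\tau_*)$ take a real Gaussian, normalized in $L^2$, of width $\Lambda^{-1}$ in the direction $e$ and of width one in the orthogonal directions. Its Wigner function is transported by the flow of \eqref{Jacobi}. Thus $|w(\tau)|^2$ is the density of $J(\tau)$, where $J$ solves \eqref{Jacobi} with Gaussian random data. Here $J(-\tau_*)\cdot e$ has variance about $\Lambda^{-2}$, $J'(-\tau_*)\cdot e$ has variance about $\Lambda^2$, and the other components have variance about one.

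The covariance $\Sigma(\tau)$ of $J(\tau)$ is $O(\Lambda^2)$. At $\tau_*$ it is $O(1)$, because the large component of the data is carried by $J_*$. Constancy of the Wronskian gives $J(\tau_*)\cdot J_*'(\tau_*)=J(-\tau_*)\cdot e$. Therefore $\det\Sigma(\pm\tau_*)\les\Lambda^{-2}$, and
$$\|w(\pm\tau_*)\|_1\approx(\det\Sigma(\pm\tau_*))^{1/4}\les\Lambda^{-1/2}.$$
On $|X|\ge cF^{1/2}$ the Gaussian is $O(b^{-\infty})$ with any polynomial weight, and $V$ belongs to $L^2+L^\infty$. Together with \eqref{cubic} this gives
$$\int_{-\tau_*}^{\tau_*}\|rw\|_2\,d\tau\les\delta^3+o(1).$$

Let $\psi_\pm$ be $w(\pm\tau_*)$ in the original variables, normalized in $L^2$. For $\delta$ small and $b$ large we have shown that
$$|\la\psi_+,e^{-itH}\psi_-\ra|\ge\tfrac34,\qquad\|\psi_+\|_1\|\psi_-\|_1\les t^{n/2}\Lambda^{-1}.$$
The momentum of $\psi_-$, divided by $v$, has mean $e_1+O(\theta)$ and spread $O(\theta F^{-1/2}\Lambda)$. So $\|(v^{-2}H-\frac12)\psi_-\|_2\les\theta+o(1)$, and the part of $\psi_-$ with energy below $v^2/4$ has norm at most $\frac14$ for small $\theta$. For any Borel function $0\le P\le1$ that equals one on $[v^2/4,\infty)$, we obtain
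$$\|e^{-itH}P(H)\|_{L^1\to L^\infty}\gtrsim t^{-n/2}F^{1/6}.$$
For i), fix $v^2=8E_0$ and let $b\to\infty$. Then $t\approx b^{1+\mu}$ and $F\approx b^{1-\mu}$. For ii), fix a small $\theta$ and let $b\to\infty$. Then $v\approx b^{-\mu/2}$, $t\approx b^{1+\mu/2}$ and $F\approx b^{1-\mu/2}$.
\end{proof}

\appendix
\section{Phase and Energy Estimates}\label{sec:app}

\begin{proof}[Proof of Lemma~\ref{lem:HJ}]
Let $c_1>0$ be the least point of the support of $\zeta$. If $|\eta|<c_1$, then $Z=s\eta$ never meets the support of $W$, and the integrals below vanish.

Suppose that $|\eta|\ge c_1$. As long as $|\dot Z-\eta|\le c_1/2$, the component of $Z$ along $\eta$ increases at a rate at least $c_1/2$. Hence
\begin{equation}\label{pass}
\int(L+|Z-z_*|)^{-m}\,ds\les L^{1-m}\qquad(m>1).
\end{equation}
Taking $m=1+\mu$ gives $|\dot Z-\eta|\les gL^{-\mu}\le\eps$. By continuity, both bounds hold for all $s\ge T$.

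Put $Y=Z/s$ and $G(s,Y)=(\nabla W)(s,sY)$. Integrating the equation of motion gives
\begin{equation}\label{integral}
Y(s)=\eta-\int_T^s\Big(1-\frac\sigma s\Big)G(\sigma,Y(\sigma))\,d\sigma,\qquad\dot Z(s)-Y(s)=-\frac1s\int_T^s\sigma G(\sigma,Y(\sigma))\,d\sigma.
\end{equation}
Let $|\alpha|=k$. By \eqref{Whyp} and \eqref{pass}, the integral of $|\partial_Y^\alpha G|$ along the trajectory over $s\le8T/c_1$ is at most a constant times
$$T^kgL^{-\mu-k}=\eps(T/L)^{k-1}\le\eps T^{(k-1)_+/2}.$$
For $s\ge8T/c_1$ we have $|z-z_*|\gtrsim s$ on the support of $W$. There $|\partial_Y^\alpha G|\les gs^{-1-\mu}\le\eps T^\mu s^{-1-\mu}$. Therefore, along each trajectory,
\begin{equation}\label{Gbound}
\int_T^\infty|\partial_Y^\alpha G|\,d\sigma+\Big(\frac sT\Big)^{\mu/2}\frac1s\int_T^s\sigma|\partial_Y^\alpha G|\,d\sigma\les\eps T^{(k-1)_+/2}.
\end{equation}

Differentiate the first equation of \eqref{integral} in $\eta$. For small $\eps$, \eqref{Gbound} gives $\partial_\eta Y=I+O(\eps)$ on all of $\R^n$. So $\eta\mapsto Y$ is a global diffeomorphism. Higher derivatives obey
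$$|\partial_\eta^\alpha Y|\les T^{(|\alpha|-1)/2}$$
by induction. Indeed, the term containing $\partial_\eta^\alpha Y$ has a coefficient with integral $O(\eps)$ and can be absorbed. A term with $j$ derivatives on $G$ and factors $\partial^{\alpha_1}Y,\dots,\partial^{\alpha_j}Y$ contributes at most
$$T^{(j-1)/2}\prod_iT^{(|\alpha_i|-1)/2}=T^{(|\alpha|-1)/2}.$$
The inverse map obeys the same bounds. The method of characteristics now gives a global solution $S$ with $\nabla S(s,Z)=\dot Z$. Thus $B=\dot Z-Y$, and \eqref{Bbound} follows from the second equation of \eqref{integral}, from \eqref{Gbound}, and from the chain rule. This proves i).

For $u=e^{iS}a$, the Hamilton--Jacobi equation gives
$$e^{-iS}(i\partial_s-H_0-W)u=i\big(\partial_sa+\nabla S\cdot\nabla a+\tfrac12a\Delta S\big)+\tfrac12\Delta a.$$
Substituting $a=s^{-n/2}w(s,z/s)$, $\nabla S=Y+B$ and $\Delta S=(n+\dv B)/s$ proves ii).

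The curve $Y_0(s)=Z(s,\eta)/s$ satisfies $\dot Y_0=B(s,Y_0)/s$. In the variables $(s,X)$ we therefore have
$$\cL=\partial_s+\frac1s\Big(\tilde B\cdot\nabla_X+\frac12\dv_X\tilde B\Big)-\frac{iT}{2s^2}\Delta_X,$$
where $\tilde B(s,X)=T^{1/2}\big(B(s,Y_0+T^{-1/2}X)-B(s,Y_0)\big)$. By \eqref{Bbound},
$$|\tilde B|\les(T/s)^{\mu/2}|X|,\qquad|\partial_X^\alpha\tilde B|\les(T/s)^{\mu/2}\quad(|\alpha|\ge1).$$
The operator $\cL-\partial_s$ is skew-symmetric on $L^2(dX)$. For $|\alpha|+|\beta|\le k$, the bounds on $\tilde B$ give
$$\|[\cL,X^\alpha\partial_X^\beta]w\|_{L^2(dX)}\les\Big(\frac1s\Big(\frac Ts\Big)^{\mu/2}+\frac T{s^2}\Big)\|w\|_k.$$
The integral of this coefficient over $[T,\infty)$ does not depend on $T$. Gronwall's inequality yields \eqref{energy}.
\end{proof}

\end{document}
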